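\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Intersections of self-similar sets\\ without Diophantine conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Furstenberg's intersection inequality, for lower dimension, for every non-resonant pair of self-similar sets in the line with the open set condition. The sets need not be homogeneous, and their ratios may be arbitrarily Liouville. When the dimensions sum to at most one, this determines exactly which pairs share a uniformly perfect set. We also obtain the analogous result for slices of planar self-similar sets, and the Feng--Huang--Rao embedding conjecture on the line under the open set condition. The proof rests on a new largeness property of $\alpha\beta$-sets.
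\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and results}

Let $X,Y\subseteq\R$ be the attractors of finite systems $\Phi=\{\varphi_i\}$ and $\Psi=\{\psi_j\}$, each consisting of at least two invertible affine contractions. Write $\alpha_i,\beta_j\in(0,1)$ for the absolute values of their derivatives. For a word $u$ we write $\varphi_u$ for the corresponding composition and $\alpha_u$ for its ratio, and likewise $\psi_v,\beta_v$. Going back to Furstenberg \cite{Furstenberg}, one expects that unless the two systems are arithmetically related,
\begin{equation}\label{eq:furstenberg}
\dim(g(X)\cap Y)\le\max\{0,\dim X+\dim Y-1\}
\end{equation}
for every invertible affine map $g$. Shmerkin \cite{Shmerkin} and Wu \cite{Wu} proved this when each system has a single ratio; see also Austin \cite{Austin}. In that case, magnifying a slice of $X\times Y$ changes its logarithmic slope by an irrational rotation.

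With several ratios, the slope follows a \emph{multi-rotation orbit}: a sequence in $\R/\Z$ whose increments are taken from a finite set, in an order we do not control. With two increments this is an $\alpha\beta$-orbit. Such orbits can be small. Katznelson \cite{Katznelson} found infinite ones whose closure has Hausdorff dimension zero. Feng and Xiong \cite{FengXiong} showed that the box dimension of an infinite orbit is positive, but Hochman \cite{HochmanAB} showed that it can vanish once a set of times of small density is discarded. Thus an orbit may spend almost all of its time in a zero-dimensional set, and this defeats arguments that average along it.

Earlier work avoids such orbits by Diophantine assumptions. Algom, Hochman and Wu \cite{AHW} proved in this way the embedding conjecture of Feng, Huang and Rao \cite{FHR}, a weak form of \eqref{eq:furstenberg}, for strongly separated sets with algebraic or Lebesgue-typical ratios. Recently Shmerkin and Usuki \cite{SU} proved \eqref{eq:furstenberg} for upper box dimension, assuming the open set condition and a polynomial lower bound on $|\log\alpha_u-\log\beta_v|$ along a sequence of word lengths. They suggest that it should be enough to assume $\alpha_u\neq\beta_v$ for all non-empty words $u,v$.

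We prove an inequality of the form \eqref{eq:furstenberg} with no Diophantine assumption. The arithmetic hypothesis is slightly weaker than the one just mentioned.

\begin{defn}
The systems $\Phi,\Psi$ are \emph{resonant} if there are words $u\ne u'$ and $v\ne v'$ with $\alpha_u=\alpha_{u'}=\beta_v=\beta_{v'}$.
\end{defn}

Let $\dim_L$ denote lower dimension (see Section \ref{sec:notation}). A set has positive lower dimension exactly when it is uniformly perfect. For Ahlfors regular sets, such as self-similar and self-conformal sets with the open set condition, $\dim_L$ equals the Hausdorff dimension $\dim$.

\begin{thm}\label{thm:main}
Suppose that $\Phi,\Psi$ satisfy the open set condition and are not resonant. Then for every $C^1$ diffeomorphism $g$ of $\R$ and every non-empty $F\subseteq g(X)\cap Y$,
\[
\dim_LF\le\max\{0,\dim X+\dim Y-1\}.
\]
\end{thm}

The hypothesis is the right one. Indeed, for small sets we get a complete classification.

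\begin{cor}\label{cor:classification}
Suppose that $\Phi,\Psi$ satisfy the open set condition and $\dim X+\dim Y\le1$. The following are equivalent.
\begin{enumerate}
\item For some $C^1$ diffeomorphism $g$, the set $g(X)\cap Y$ contains a uniformly perfect set.
\item $\Phi$ and $\Psi$ are resonant.
\item For some $0<\lambda<1/2$, both $X$ and $Y$ contain an affine copy of the central Cantor set $\{\sum_{k\ge0}e_k\lambda^k\mid e_k\in\{0,1\}\}$.
\end{enumerate}
\end{cor}

The special case in which $F$ is all of $g(X)$ gives the embedding conjecture on the line for targets with the open set condition. This is the problem that motivated \cite{FengXiong,HochmanAB}.

\begin{cor}\label{cor:embedding}
Suppose that $X$ is not a point, that $\Psi$ satisfies the open set condition, and that $\dim Y<1$. If $g(X)\subseteq Y$ for a $C^1$ diffeomorphism $g$, then every $\log\alpha_i$ is a non-negative rational combination of the $\log\beta_j$.
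\end{cor}

The proof also applies to planar sets with rotations. For these, the slicing bound for lines is known for homogeneous systems with an irrational rotation \cite{Shmerkin,Wu}, and under a Diophantine condition on the angles \cite{SU}. A homothety is an affine map whose linear part is a real scalar.

\begin{thm}\label{thm:planar}
Let $K\subseteq\R^2$ be the attractor of a finite system of orientation-preserving contracting similarities with the open set condition. Suppose that the semigroup they generate does not contain two homotheties with different fixed points. Then for every $C^1$ arc $\Gamma$ and every non-empty $F\subseteq K\cap\Gamma$,
\[
\dim_LF\le\max\{0,\dim K-1\}.
\]
\end{thm}

When $\dim K\le1$ the hypothesis is again necessary, since high powers of two such homotheties generate a uniformly perfect subset of a line.

We stress that these theorems concern lower dimension, which may be smaller than Hausdorff dimension. We do not prove \eqref{eq:furstenberg} for Hausdorff dimension at the parameters excluded by \cite{SU}. Our results show that an excess intersection at such parameters cannot be witnessed by a set that is large at all locations and scales.

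The arithmetic input is the following property of multi-rotations, which holds for all parameters.

\begin{thm}\label{thm:orbits}
Let $(t_j)_{j\ge0}$ be a multi-rotation orbit taking infinitely many values. There is a $c>0$ with the following property. For every $Q>1$ there are arbitrarily small $\delta>0$ for which some finitely supported probability measure $\rho$ on $\{t_j\}$ satisfies
\[
\rho(I)\le|I|^c\qquad\text{for all arcs $I$ with }\delta^Q\le|I|\le\delta.
\]
\end{thm}

The point is that $c$ does not depend on $Q$. In the language of \cite{FFK}, the upper $\theta$-intermediate dimensions of the orbit stay bounded away from zero as $\theta\to0$, even in Katznelson's examples.

\subsection{Sketch of the proof}

A subset of a slice with excess lower dimension yields a tree of lines, every one of which carries a large Cantor set. If along every branch the slope takes finitely many values, then slopes recur, and this produces a resonance. Otherwise we apply Theorem \ref{thm:orbits} to one branch. It selects certain times, possibly very rare ones, at which the slopes are spread out over a wide range of scales. This is where lower dimension is needed: the slice must still be large at these times.

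We then average over a further stretch of time. The stretch is long enough to make the resulting random point and line nearly invariant under magnification, and short enough to keep the slopes spread out. At a suitable scale, the point says almost nothing about the fine digits of the slope, so these digits can be resampled. Resampling moves the line transversally by a uniformly perfect amount, which must increase entropy. By symmetry it does not, and this is the contradiction.

The comparison of two nearby directions inside a thin tube comes from work of Orponen \cite{OrponenA,OrponenR} and Wu \cite{WuC}, and is related to the renormalization of embeddings in \cite{AHW}. The entropy increase rests on Hochman's inverse theorem \cite{HochmanI}. That uniformly perfect measures improve dimension under convolution was shown, for $L^q$ dimensions, by Rossi and Shmerkin \cite{RS}, and the inverse theorem was applied to nearly independent variables by Jordan and Rapaport \cite{JR}. The new ingredients are Theorem \ref{thm:orbits} and the finite-range averaging that lets us use it.

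\subsection{Organization}

After fixing notation in Section \ref{sec:notation}, we prove Theorem \ref{thm:orbits} in Section \ref{sec:orbits} and the entropy estimate in Section \ref{sec:growth}. Section \ref{sec:cantor} builds the tree of lines, and Section \ref{sec:slopes} shows that each branch has finitely many slopes. The remaining results are deduced in Section \ref{sec:conclusion}.

\section{Notation}\label{sec:notation}

Logarithms are to base $2$. Let $N(E,r)$ be the least number of closed $r$-balls that cover $E$. The lower dimension $\dim_LF$ of a bounded set with more than one point is the supremum of those $s\ge0$ for which there is a $c>0$ with
\[
N(F\cap B(x,R),r)\ge c(R/r)^s\qquad\text{for }x\in F,\ 0<r<R\le\diam F.
\]
A point has lower dimension zero. Lower dimension is a bi-Lipschitz invariant; see \cite{Fraser}. A $C^1$ arc is the image of a compact interval under an injective $C^1$ map with non-vanishing derivative.

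Let $\cD_n$ be the partition of $\R^d$ into dyadic cells of side $2^{-n}$, and for a random variable $U$ let $[U]_n$ be the cell containing it. We write $H$ for Shannon entropy and $I$ for mutual information. We say that $V$ \emph{nearly determines} $U$ if, given $V$, there are $O(1)$ possible values of $U$. Then $H(U|V)=O(1)$. We also use the following consequence of Fano's inequality: if two distributions $p,p'$ on a set of $k$ elements are at total variation distance $\tau$, then
\begin{equation}\label{eq:fano}
|H(p)-H(p')|\le1+\tau\log k.
\end{equation}

\section{Multi-rotation orbits on wide ranges of scales}\label{sec:orbits}

Here we prove Theorem \ref{thm:orbits}. We lift the orbit to a lattice path and isolate the subspace spanned by the best near-relations among the increments. The path must eventually leave this subspace. Either it gets far away before the errors in the near-relations add up, or those errors sweep out an interval first. In both cases the orbit is spread out.

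\subsection{Reduction to a lattice path}

Since $\delta$ may be taken small and $c$ may be decreased, it is enough to get $\rho(I)=O(|I|^c)$ with a constant independent of $\delta$. Represent $t_j$ in $[0,1)$. The real increments still lie in a finite set, and it is enough to consider real intervals $I$.

The increments generate a group isomorphic to $\Z^D$. So $t_j=t_0+L(v_j)$, where $L$ is a linear form on $\R^D$ that is injective on $\Z^D$, and $(v_j)$ is a path in $\Z^D$ with bounded steps and $v_0=0$. The path is unbounded, because the orbit is infinite.

Let $V_0$ be a rational subspace of least dimension such that $\dist(v_j,V_0)$ is bounded. Then $V_0\ne\{0\}$. Write $v_j=v_j'+e_j$, with $v_j'\in V_0\cap\Z^D$, $v_0'=0$, and $e_j$ in a finite set. A distribution on indices that gives the required bound for $L(v_j')$ also gives it for $t_j$, with a larger constant. Replacing $\Z^D$ by $V_0\cap\Z^D$, we may therefore assume that $t_j=L(v_j)$ and that
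\begin{equation}\label{eq:escape}
\sup_j\dist(v_j,V)=\infty\quad\text{for every proper rational subspace }V\subset\R^D.
\end{equation}
Let $R\ge1$ bound the steps $|v_{j+1}-v_j|$.

\subsection{Near-relations}

Call $q\in\Z^D$ an \emph{$(N,a)$-relation} if $|q|\le N$ and $|L(q)|\le N^{-a}$. Suppose that $q_1,\dots,q_r$ are independent $(N,a)$-relations with span $V$. They span a parallelepiped of volume at least $1$, so a unit vector of $V$ has coordinates at most $N^{r-1}$ in this basis. Hence
\begin{equation}\label{eq:normL}
\|L|_V\|\le rN^{r-1-a}.
\end{equation}
In particular, for large $N$ there are no $D$ independent $(N,D)$-relations. Let $r\in\{0,\dots,D-1\}$ be least such that, for some $a_0\ge1$,
\begin{equation}\label{eq:rank}
\text{for all large $N$ there are no $r+1$ independent $(N,a_0)$-relations.}
\end{equation}
Fix such an $a_0$. We prove the bound $\rho(I)=O(|I|^{1/(4a_0)})$.

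Given $Q>1$, put $B=4a_0Q$ and $a=16DQBa_0$. By minimality of $r$, there are arbitrarily large $N$ for which there exist $r$ independent $(N,a)$-relations $q_1,\dots,q_r$. Fix a large such $N$, let $V$ be their span, and split
\[
L=L_0+L_1,
\]
where $L_0$ and $L_1$ are $L$ composed with the orthogonal projections to $V$ and $V^\perp$, respectively. By \eqref{eq:normL},
\[
R\|L_0\|\le h,\qquad\text{where }h=N^{-a/2}.
\]
For any $v\in\Z^D$, subtracting an integer combination of the $q_i$ gives a $v'\in\Z^D$ with
\begin{equation}\label{eq:reduce}
v-v'\in V,\qquad|v'|\le\dist(v,V)+rN.
\end{equation}

\begin{lem}\label{lem:gap}
If $N\le M\le N^B$, $v\in\Z^D\setminus V$ and $\dist(v,V)\le M$, then $|L_1(v)|\ge M^{-2a_0}$.
\end{lem}

\begin{proof}
Take $v'$ as in \eqref{eq:reduce}, so $|v'|\le DM$. The $q_i$ are $(DM,a_0)$-relations and $v'$ is independent of them. By \eqref{eq:rank}, $|L(v')|>(DM)^{-a_0}$. Since $a/2>B(a_0+1)$ and $N$ is large, $|L_0(v')|\le hDM\le\frac12(DM)^{-a_0}$. Thus $|L_1(v)|=|L_1(v')|\ge\frac12(DM)^{-a_0}\ge M^{-2a_0}$.
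\end{proof}

\subsection{Proof of Theorem \ref{thm:orbits}}

Let $k$ be the first time at which
\[
\dist(v_k,V)\ge N^B\qquad\text{or}\qquad|L_0(v_k)|\ge N^{-B}.
\]
It exists by \eqref{eq:escape}. For $j\le k$ we have $\dist(v_j,V)\le2N^B$ and $|L_0(v_j)|\le2N^{-B}$.

\emph{Case 1: $\dist(v_k,V)\ge N^B$.} Let $E$ be the set of projections of $v_0,\dots,v_k$ to $V^\perp$. Choose one index $j\le k$ for each point of $E$, and let $\rho$ be the law of $t_j$ for $j$ uniform among the chosen indices. Put $\delta=N^{-4a_0}$, so that $\delta^Q=N^{-B}$.

Let $\delta^Q\le|I|\le\delta$ and $M=|I|^{-1/(4a_0)}$. Then $N\le M\le N^{B/4}$. If $i\neq j$ are chosen indices with $t_i,t_j\in I$, then
\[
|L_1(v_i-v_j)|\le|I|+4N^{-B}\le5|I|<M^{-2a_0}.
\]
By Lemma \ref{lem:gap}, the corresponding points of $E$ are more than $M$ apart. So the balls of radius $M/2$ around the points of $E$ that contribute to $\rho(I)$ are disjoint. The projected path has steps at most $R$ and diameter greater than $M$, so it has at least $\lfloor M/2R\rfloor$ distinct points in each ball. Hence $\rho(I)=O(1/M)=O(|I|^{1/(4a_0)})$.

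\emph{Case 2: $|L_0(v_k)|\ge N^{-B}$.} Say $L_0(v_k)>0$; the other sign is symmetric. The sequence $L_0(v_j)$ starts at $0$ and has steps at most $h$. So by time $k$ it visits each interval $[ih,(i+1)h)$ with $0\le i<\lfloor N^{-B}/h\rfloor$. Choose one index for each of these intervals, and define $\rho$ from the chosen indices as before.

By \eqref{eq:reduce}, $L_1(v_j)$ takes $O(N^{BD})$ values for $j\le k$. For each of them, at most $|I|/h+2$ chosen indices have $t_j\in I$. Hence for $|I|\ge h$,
\[
\rho(I)=O\Big(N^{BD}\cdot\frac{|I|}{h}\cdot hN^B\Big)=O(N^{2BD}|I|).
\]
Put $\delta=N^{-4BD}$. Then $\delta^Q\ge h$, and $\rho(I)=O(|I|^{1/2})$ whenever $\delta^Q\le|I|\le\delta$. \qed

\section{Entropy growth under near-independence}\label{sec:growth}

We use Hochman's inverse theorem in the following form. It follows from \cite[Theorem 2.7]{HochmanI} by averaging the entropies of the components at each level.

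\begin{thm}[Hochman]\label{thm:inverse}
For every $\varepsilon_1>0$ and $p\in\N$ there is a $\delta_1>0$ such that the following holds for all large $M$. If $\mu,\nu$ are probability measures on $[0,1]$ and
\[
H(\mu*\nu,\cD_M)<H(\mu,\cD_M)+\delta_1M,
\]
then all but at most $\varepsilon_1M$ of the $j\in\{1,\dots,M\}$ satisfy
\[
H(\mu,\cD_{j+p}|\cD_j)\ge(1-2\varepsilon_1)p\qquad\text{or}\qquad H(\nu,\cD_{j+p}|\cD_j)\le2\varepsilon_1p.
\]
\end{thm}

We need a version in which the summands are only nearly independent, but one of them branches at every scale.

\begin{defn}
Let $(\Omega,\nu)$ be a probability space with finite partitions $\cA_0,\dots,\cA_n$, each refining the previous one. A random variable $\xi:\Omega\to[-C,C]$ is \emph{$(C,\gamma)$-branching} if for every $k\le n$, every $A\in\cA_k$ with $\nu(A)>0$ and every interval $J$,
\[
\diam\xi(A)\le C2^{-k},\qquad\nu(\xi\in J\mid A)\le C(2^k|J|)^\gamma.
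\]
\end{defn}

Now let $\PP\ll\nu$ be a second probability measure, and let $U:\Omega\to[0,1)$ have law $\mu$ under $\PP$. Define
\begin{equation}\label{eq:Delta}
\Delta=\sum_{A\in\cA_n,\,J\in\cD_n}\PP(A,\,U\in J)\log\frac{\PP(A,\,U\in J)}{\nu(A)\mu(J)}.
\end{equation}
This is the mutual information of $\cA_n$ and $[U]_n$ under $\PP$, plus the relative entropy of $\PP$ with respect to $\nu$ on $\cA_n$. In particular it is at least that mutual information.

\begin{prop}\label{prop:growth}
For $C\ge1$, $\gamma>0$ and $0<\varepsilon\le1/8$ there is a $\delta>0$ such that the following holds for all large $n$. Let $\xi$ be $(C,\gamma)$-branching and $2^{-\varepsilon n}\le|t|\le1$. Suppose that, with entropies computed under $\PP$,
\[
\Delta\le\delta n\qquad\text{and}\qquad H([U+t\xi]_n)\le H([U]_n)+\delta n.
\]
Then $H([U]_n)\ge(1-7\varepsilon)n$.
\end{prop}

\begin{proof}
Implied constants depend only on $C,\gamma$. Put $\varepsilon_1=\min\{\varepsilon,\gamma/4\}$. We choose a large $p$, take $\delta_1$ from Theorem \ref{thm:inverse}, choose a large $M$, and set $\delta=M^{-3}$.

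\emph{Components.} Let $d=\lfloor-\log(C|t|)\rfloor$, so that $-O(1)\le d\le\varepsilon n$. Let $\mathcal K$ be the set of positive multiples $k$ of $M$ with $k+M+\max\{d,0\}\le n$. Then
\[
|\mathcal K|\ge(1-\varepsilon)n/M-2\ge n/2M.
\]
Choose $k$ uniformly in $\mathcal K$, and then $(A,J)\in\cA_k\times\cD_{k+d}$ with probability $\PP(A,\,U\in J)$. Let $\EE$ denote expectation over this choice. Let $\mu'$ be $\mu(\cdot\mid J)$, and let $\nu'$ be the law of $t\xi$ under $\nu(\cdot\mid A)$, both dilated by $2^{k+d}$ and translated into $[0,1]$.

For $1\le j\le M$, conditioning on $\cA_{k+j}$ writes $\nu'$ as a mixture of measures of diameter at most $2^{-j}$, each giving mass $O(2^{-\gamma p})$ to every interval of length $2^{-j-p}$. By concavity of conditional entropy, for large $p$,
\begin{equation}\label{eq:nonatomic}
H(\nu',\cD_{j+p}|\cD_j)\ge\gamma p-O(1)>2\varepsilon_1p.
\end{equation}

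\emph{Local independence.} Consider the two distributions on $\cA_n\times\cD_n$ that appear in \eqref{eq:Delta}. Condition both on $(A,J)$, restrict them to $\cA_{k+M}\times\cD_{k+d+M}$, and let $\tau$ be the total variation distance between the results. By the chain rule for relative entropy, their mean relative entropy is at most $\Delta/|\mathcal K|\le2\delta M$. So Pinsker's inequality gives
\[
\EE\tau=O(\sqrt{\delta M})=O(1/M).
\]

\emph{Local growth.} Write $S=U+t\xi$. The pair $(A,J)$ nearly determines $[S]_{k+d}$. Given $(A,J)$, and under either distribution, $[S]_{k+d+M}$ is within a bounded number of cells of a fixed function of the atom of $\cA_{k+M}\times\cD_{k+d+M}$. This function takes $O(2^M)$ values. Since conditioning reduces entropy, \eqref{eq:fano} gives
\[
\frac1{|\mathcal K|}\sum_{k\in\mathcal K}H([S]_{k+d+M}\,|\,[S]_{k+d})\ge\EE H(\mu'*\nu',\cD_M)-O(1+M\,\EE\tau).
\]
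On the other hand,
\begin{equation}\label{eq:localU}
\frac1{|\mathcal K|}\sum_{k\in\mathcal K}H([U]_{k+d+M}\,|\,[U]_{k+d})=\EE H(\mu',\cD_M).
\end{equation}
Both sums telescope, from level $M+d$ to a level between $n-O(M)$ and $n$. Since $|S-U|\le2^{-d}$, the entropies of $S$ and $U$ at level $M+d$ differ by $O(M)$. Putting $G=H(\mu'*\nu',\cD_M)-H(\mu',\cD_M)$, we conclude that for large $n$,
\[
\EE G\le\frac{\delta n+O(M)}{|\mathcal K|}+O(1)=O(1).
\]

Always $G\ge-O(1)$. So if $M$ is large, Markov's inequality gives $G<\delta_1M$ with probability at least $1-\varepsilon$. On this event, Theorem \ref{thm:inverse} and \eqref{eq:nonatomic} imply
\[
H(\mu',\cD_M)\ge\frac1p\sum_{j=1}^MH(\mu',\cD_{j+p}|\cD_j)-p\ge(1-3\varepsilon)M-p\ge(1-4\varepsilon)M.
\]
By \eqref{eq:localU}, $H([U]_n)\ge(1-5\varepsilon)M|\mathcal K|\ge(1-7\varepsilon)n$.
\end{proof}

\section{Cantor sets in slices}\label{sec:cantor}

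\subsection{Setup}

We treat Theorems \ref{thm:main} and \ref{thm:planar} together, assuming for now only the open set condition. In the \emph{product case}, $K=X\times Y$ and the \emph{cylinder maps} are the maps $\varphi_u\times\psi_v$. In the \emph{conformal case}, $K$ is the attractor of a system of orientation-preserving planar similarities, and the cylinder maps are their compositions. Let $\sigma=\dim K$; in the product case $\sigma=\dim X+\dim Y$. By the open set condition, a cylinder map determines its word or pair of words.

Let $r_{\min}$ be the smallest ratio of a defining map. A cylinder map has \emph{level $n$} if both its singular values lie in $[r_{\min}2^{-n},r_{\min}^{-1}2^{-n}]$. Let $\cC_k$ be the set of cylinder maps for which each word has ratio at most $2^{-k}$, while its proper prefixes do not. These maps have level $k$, and their images of $K$ cover $K$. Truncating words assigns to each $f'\in\cC_{k+n}$ an \emph{ancestor} $f\in\cC_k$. Then $f'(K)\subseteq f(K)$, and $f^{-1}f'$ is a cylinder map of level $n$.

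We use three standard facts. The first two follow from the open set condition, and the third holds because the linear parts commute.
\begin{itemize}
\item[(K1)] $N(K,2^{-n})=O(2^{\sigma n})$.
\item[(K2)] A set of diameter $O(2^{-n})$ meets $f(K)$ for $O(1)$ cylinder maps $f$ of level $n$.
\item[(K3)] The cylinder maps of level at most $n$ have $(n+2)^{O(1)}$ different linear parts.
\end{itemize}

In the product case, call a line $\ell$ \emph{admissible} if it is not parallel to an axis, and let $s(\ell)\in\R$ be the logarithm of the absolute value of its slope. In the conformal case all lines are admissible, and $s(\ell)\in\R/\pi\Z$ is the angle of $\ell$. For a cylinder map $f$,
\begin{equation}\label{eq:cocycle}
s(f^{-1}\ell)=s(\ell)+\chi(f),
\end{equation}
where $\chi(\varphi_u\times\psi_v)=\log(\alpha_u/\beta_v)$ in the product case, and $-\chi(f)$ is the rotation angle of $f$ in the conformal case.

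\subsection{Adapted Cantor sets}

For integers $b\ge2$ and $m\ge1$, give $\{1,\dots,b\}^\N$ the metric in which two sequences whose longest common prefix has length $j$ are at distance $2^{-mj}$. Let $[w]$ be the set of sequences that begin with the word $w$.

\begin{defn}
A \emph{$(b,m)$-Cantor set} is a bi-Lipschitz embedding $\zeta:\{1,\dots,b\}^\N\to K$. It is \emph{adapted} if there are maps $f_w\in\cC_{m|w|}$, one for each finite word $w$, such that $f_w$ is the ancestor of every $f_{wi}$ and $\zeta([w])\subseteq f_w(K)$.
\end{defn}

For an adapted Cantor set, the magnifications
\[
\zeta_w(\omega)=f_w^{-1}\zeta(w\omega)
\]
take values in $K$ and are bi-Lipschitz with constants independent of $w$.

\begin{lem}\label{lem:adapt}
There is a constant $C_0$, depending only on the defining maps, such that every $(b,m)$-Cantor set with $b>C_0$ contains an adapted $(\lceil b/C_0\rceil,m)$-Cantor set.
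\end{lem}

\begin{proof}
After prefixing a fixed word, we may assume that $\zeta$ is $1$-Lipschitz. Call a pair $(w,f)$ \emph{$0$-good} if $f\in\cC_{m|w|}$ and $f(K)$ meets $\zeta([w])$. By (K2), each $w$ belongs to at least one and at most $C_0$ such pairs. Call $(w,f)$ \emph{$(k+1)$-good} if it is $0$-good and, for at least $b/C_0$ symbols $i$, there is a $k$-good pair $(wi,f')$ such that $f$ is the ancestor of $f'$. By induction, $(k+1)$-good pairs are $k$-good.

Every $w$ belongs to a $k$-good pair for every $k$. Indeed, suppose that this holds for $k$, and pick a $k$-good pair $(wi,f_i')$ for each $i$. The ancestor of $f_i'$ forms a $0$-good pair with $w$. So one ancestor occurs at least $b/C_0$ times, and gives a $(k+1)$-good pair.

By finiteness, the empty word belongs to a pair that is $k$-good for all $k$, and every such pair has successors of the same kind for at least $b/C_0$ symbols. This gives a subtree with $\lceil b/C_0\rceil$ children at each node, together with maps $f_w$. For a branch $\omega$ of the subtree, the compact sets $f_w(K)$ along $\omega$ are nested and their distances to $\zeta(\omega)$ tend to zero. So they all contain $\zeta(\omega)$, and the restriction of $\zeta$ to the subtree is adapted.
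\end{proof}

\begin{lem}\label{lem:straighten}
Let $\Gamma$ be a $C^1$ arc whose tangent lines are admissible, and let $F\subseteq K\cap\Gamma$ satisfy $\dim_LF>\max\{0,\sigma-1\}$. Then some admissible line contains an adapted $(b,m)$-Cantor set with $\frac1m\log b>\max\{0,\sigma-1\}$.
\end{lem}

\begin{proof}
Fix $\gamma'$ with $\max\{0,\sigma-1\}<\gamma'<\dim_LF$. Let $m$ be large, $\lambda=2^{-m}$ and $R=\diam F$. For $z\in F$ and $j\ge0$, the set $F\cap B(z,R\lambda^j)$ contains $b_0=\lfloor c\lambda^{-\gamma'}\rfloor$ points that are $5R\lambda^{j+1}$-separated, where $c>0$ does not depend on $m,j,z$. Starting from any point of $F$, choose such points recursively. Taking limits along branches gives a $(b_0,m)$-Cantor set in $\overline F\subseteq K\cap\Gamma$. Indeed, branches that split after $j$ steps have limits at distance between $R\lambda^{j+1}$ and $4R\lambda^j$.

By Lemma \ref{lem:adapt}, pass to an adapted Cantor set $\zeta$ inside this one. Fix a branch $\omega$, with prefixes $w_j$. Along a subsequence, the maps $\zeta_{w_j}$ converge to a bi-Lipschitz map $\zeta'$ into $K$, and the linear parts of $\lambda^jf_{w_j}^{-1}$ converge to an invertible matrix, which is diagonal in the product case. Chords of $\Gamma$ near $\zeta(\omega)$ converge in direction to the tangent at that point. Hence all chords of $\zeta'$ have the same admissible direction, and $\zeta'$ lies in an admissible line.

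Apply Lemma \ref{lem:adapt} once more, to $\zeta'$. The result has $b\ge b_0/C_0^2$, which is large enough when $m$ is large.
\end{proof}

\section{Finitely many slopes along each branch}\label{sec:slopes}

The following is the main step of the paper.

\begin{prop}\label{prop:finite}
Let $\zeta$ be an adapted $(b,m)$-Cantor set in an admissible line $\ell$, and suppose that $\gamma=\frac1m\log b>\sigma-1$. Put $\ell_w=f_w^{-1}\ell$. Then along every branch, $s(\ell_w)$ takes only finitely many values.
\end{prop}

Suppose that along some branch it takes infinitely many. The maps $f_w^{-1}f_{wi}$ have level $m$, so by \eqref{eq:cocycle} the increments of $s(\ell_w)$ lie in a finite set. In the product case the numbers $s(\ell_w)$ are also bounded, uniformly in $w$. In either case, after rescaling they form an infinite multi-rotation orbit. Let $0<c\le1$ be the exponent given by Theorem \ref{thm:orbits}.

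In this section, implied constants depend only on the defining maps and on the Cantor set. Put
\[
\kappa=1+\gamma-\sigma\in(0,1],\qquad\varepsilon=\kappa/8,\qquad r=\lceil1/\varepsilon\rceil.
\]
We shall choose a small $\eta\in(0,1)$, then a large $Q$, and finally a large scale $n_*$.

\subsection{A random point on a random line}

By Theorem \ref{thm:orbits}, for arbitrarily large $n_*$ there is a random node $w_*$ of our branch, taking finitely many values, such that
\begin{equation}\label{eq:start}
H([s(\ell_{w_*})]_n)\ge cn-O(1)\qquad\text{for }n_*\le n\le Qn_*.
\end{equation}
Let $T=\lceil(Qn_*)^2\rceil$. Independently of $w_*$, choose an integer uniformly in $\{0,\dots,T-1\}$, and extend $w_*$ by that many independent uniform symbols. Call the resulting word $w$. Let $\omega$ be a further sequence of independent uniform symbols, and define
\[
\Lambda=\ell_w,\qquad Z=\zeta_w(\omega)\in K\cap\Lambda.
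\]
With $e(\theta)=(\cos\theta,\sin\theta)$ and $e^\perp(\theta)=(-\sin\theta,\cos\theta)$, write
\[
\Lambda=\{z\mid\langle z,e^\perp(\Theta)\rangle=P\},\qquad\Theta\in[0,\pi),
\]
and let $[\Lambda]_n=([\Theta]_n,[P]_n)$. Note that $P=O(1)$.

The cell $[\Theta]_n$ nearly determines $[s(\Lambda)]_n$. By \eqref{eq:cocycle} and (K3), the difference $s(\Lambda)-s(\ell_{w_*})$ takes $T^{O(1)}$ values. Since $\log T=o(n_*)$, \eqref{eq:start} gives
\begin{equation}\label{eq:spread}
H([\Theta]_n)\ge cn/2\qquad\text{for }n_*\le n\le Qn_*.
\end{equation}

For $i\ge0$, define the random cylinder map
\[
h_i=f_w^{-1}f_{w\omega_1\dots\omega_i}.
\]
It has level $mi$, and $Z\in h_i(K)$.

\subsection{Choosing a scale}

Define
\begin{align*}
E(n)&=H([Z]_n\,|\,[\Theta]_n)+H([Z]_n\,|\,[\Lambda]_n),\\
D(n)&=I([Z]_{2n};[\Theta]_{2n}\,|\,[\Theta]_n)+I([Z]_n;[\Lambda]_{2n}\,|\,[\Lambda]_n).
\end{align*}

\begin{lem}\label{lem:defect}
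If $n\le Qn_*$ is a multiple of $m$, then $D(n)\le2E(n)-E(2n)+O(1)$.
\end{lem}

\begin{proof}
Let $h=h_{n/m}$, $Z'=h^{-1}Z$ and $\Lambda'=h^{-1}\Lambda$, and let $\Theta'$ be the angle of $\Lambda'$. The pair $(Z',\Lambda')$ is constructed like $(Z,\Lambda)$, except that $w_*$ is extended by $n/m$ more symbols. So their laws are at total variation distance at most $n/T$. By \eqref{eq:fano}, their entropies at level $n$ differ by $O(1+n^2/T)=O(1)$.

By (K2), $[Z]_n$ nearly determines $h$. Both singular values of $h$ are comparable to $2^{-n}$. So once $h$ is given, $[\Theta]_n$ nearly determines $[\Theta']_n$, the cell $[\Lambda]_{2n}$ nearly determines $[\Lambda']_n$, and $[Z']_n$ nearly determines $[Z]_{2n}$. Therefore
\begin{align*}
H([Z]_{2n}\,|\,[Z]_n,[\Theta]_n)&\le H([Z']_n\,|\,[\Theta']_n)+O(1)=H([Z]_n\,|\,[\Theta]_n)+O(1),\\
H([Z]_{2n}\,|\,[Z]_n,[\Lambda]_{2n})&\le H([Z']_n\,|\,[\Lambda']_n)+O(1)=H([Z]_n\,|\,[\Lambda]_n)+O(1).
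\end{align*}
By the chain rule, these give
\begin{align*}
H([Z]_{2n}\,|\,[\Theta]_n)&\le2H([Z]_n\,|\,[\Theta]_n)+O(1),\\
H([Z]_n\,|\,[\Lambda]_{2n})&\ge H([Z]_{2n}\,|\,[\Lambda]_{2n})-H([Z]_n\,|\,[\Lambda]_n)-O(1).
\end{align*}
Substituting into the two terms of $D(n)$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:scale}
If $Q$ is large in terms of $\eta$, and $n_*$ is large, then there are integers $n_*\le n<n^+\le n+n/r$, with $m$ dividing $n$, such that
\[
D(n)\le\eta n,\qquad H([\Theta]_{n^+}\,|\,[\Theta]_n)\ge\frac{c}{5r}n+D(n).
\]
\end{lem}

\begin{proof}
Let $J$ be a multiple of $r$ with $Jc/20r\ge2+11r/\eta$, and take $Q\geq2^{J/r+2}$. Let $N$ be the least multiple of $m$ with $rN\ge n_*$. Define $n_j=(r+j)N$ for $0\le j<r$, and $n_{j+r}=2n_j$. Then $n_*\le n_j\le Qn_*$ for $j\le J+r$, and
\[
1+\frac1{2r}\le\frac{n_{j+1}}{n_j}\le1+\frac1r.
\]
The numbers $x_j=E(n_j)/n_j$ lie in $[0,5]$. By Lemma \ref{lem:defect},
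\[
\sum_{j<J}\frac{D(n_j)}{n_j}\le2\sum_{j<J}(x_j-x_{j+r})+O(J/N)\le11r.
\]
By \eqref{eq:spread}, the numbers $y_j=H([\Theta]_{n_j})/n_j$ lie in $[c/2,2]$. So
\[
\sum_{j<J}\frac{H([\Theta]_{n_{j+1}}\,|\,[\Theta]_{n_j})}{n_j}\ge\sum_{j<J}\Big(y_{j+1}-y_j+\frac c{4r}\Big)\ge\frac{Jc}{4r}-2.
\]
By the choice of $J$, there is a $j<J$ such that $n=n_j$ and $n^+=n_{j+1}$ satisfy
\[
H([\Theta]_{n^+}\,|\,[\Theta]_n)-D(n)/\eta\ge cn/5r.
\]
The entropy on the left is at most $n^+-n\le n$, so both claims follow.
\end{proof}

Fix these $n,n^+$ for the rest of the section.

\subsection{Resampling the angle}

Let $\Theta_0$ and $\Theta_1$ be the left endpoints of $[\Theta]_n$ and $[\Theta]_{2n}$. Given $([Z]_{2n},\Theta_0)$, choose $\Theta_2$ with the conditional law of $\Theta_1$, independently of everything else. The law of $([Z]_{2n},\Theta_1,\Theta_2)$ is then unchanged when $\Theta_1$ and $\Theta_2$ are exchanged. Let $P_0$ be the left endpoint of $[P]_n$, and put
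\[
\mathcal G=([\Lambda]_n,\Theta_1,\Theta_2),\qquad t=2^n(\Theta_1-\Theta_2),
\]
\[
U=2^n(P-P_0),\qquad\xi=\langle Z,e(\Theta_0)\rangle.
\]
Thus $U\in[0,1)$, $|t|\le1$, and $t$ is a function of $\mathcal G$. We will apply Proposition \ref{prop:growth} conditionally on a suitable value of $\mathcal G$.

\begin{lem}\label{lem:apart}
With probability at least $c/6$, we have $|t|\ge2^{-\varepsilon n}$.
\end{lem}

\begin{proof}
By conditional independence and Lemma \ref{lem:scale},
\[
H([\Theta_2]_{n^+}\,|\,\Theta_1)\ge H([\Theta]_{n^+}\,|\,[\Theta]_n,[Z]_{2n})\ge H([\Theta]_{n^+}\,|\,[\Theta]_n)-D(n)\ge\frac{cn}{5r}.
\]
Given $\Theta_1$, the cell $[\Theta_2]_{n^+}$ has at most $2^{n/r}$ values, and at most three if $|\Theta_1-\Theta_2|<2^{-n^+}$. So if $q$ is the probability that $|\Theta_1-\Theta_2|\ge2^{-n^+}$, the left side is at most $qn/r+3$. Hence $q\ge c/6$ for large $n$. On that event $|t|\ge2^{-n/r}\ge2^{-\varepsilon n}$.
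\end{proof}

\begin{lem}\label{lem:symmetry}
$H([U+t\xi]_n\,|\,\mathcal G)=H([U]_n\,|\,\mathcal G)+O(1)$.
\end{lem}

\begin{proof}
Let $\widehat Z$ be the lower left corner of $[Z]_{2n}$, and put $P_i=\langle\widehat Z,e^\perp(\Theta_i)\rangle$ for $i=1,2$. The derivative of $e^\perp$ is $-e$, and $\Theta_1,\Theta_2$ are within $2^{-n}$ of $\Theta_0$. So
\[
P_1=P+O(2^{-2n}),\qquad P_2=P+(\Theta_1-\Theta_2)\xi+O(2^{-2n}).
\]
Up to $O(1)$, the entropies in the lemma are therefore $H([P_2]_{2n}\,|\,\mathcal G)$ and $H([P_1]_{2n}\,|\,\mathcal G)$. Now $\mathcal G$ carries the same information as $([P]_n,\Theta_1,\Theta_2)$, and $[P]_n$ and $[P_i]_n$ nearly determine each other. Hence
\[
H([P_i]_{2n}\,|\,\mathcal G)=H([P_i]_{2n}\,|\,[P_i]_n,\Theta_1,\Theta_2)+O(1).
\]
By symmetry, the entropy on the right is the same for $i=1,2$.
\end{proof}

For $0\le k\le n$, let $\cA_k$ be the partition generated by the maps $h_i$ with $mi\le k$. For a value $g$ of $\mathcal G$, let $\PP_g$ be the conditional probability given $\mathcal G=g$. Let $\nu_g$ be the conditional probability given only the corresponding value of $[\Lambda]_n$. We regard both as measures on the event that $[\Lambda]_n$ takes this value.

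\begin{lem}\label{lem:branching}
Under $\nu_g$, the variable $\xi$ is $(C,\gamma)$-branching, with $C=O(1)$.
\end{lem}

\begin{proof}
On the event in question $\Theta_0$ is constant. Let $i=\lfloor k/m\rfloor$. On an atom of $\cA_k$, the point $Z$ lies in the fixed set $h_i(K)$, of diameter $O(2^{-k})$. This gives the first condition.

For the second, condition further on $w$ and $\omega_1,\dots,\omega_i$, which determine both $[\Lambda]_n$ and the atom. The remaining symbols are independent and uniform. The map $\omega\mapsto\xi$ is uniformly bi-Lipschitz, because $\zeta_w$ is, and because $\Lambda$ makes an angle at most $2^{-n}$ with $e(\Theta_0)$. Since $b=2^{\gamma m}$, an interval $J$ has conditional probability $O((2^{k}|J|)^\gamma)$. Averaging over the extra conditioning preserves this bound.
\end{proof}

Let $\Delta(g)$ be the quantity \eqref{eq:Delta} for $\PP_g$, $\nu_g$ and $U$.

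\begin{lem}\label{lem:independence}
$\EE\Delta(\mathcal G)\le D(n)+O(\log n)$.
\end{lem}

\begin{proof}
We first check that $H(\cA_n\,|\,[Z]_n)=O(\log n)$. The cell $[Z]_n$ nearly determines $h_{n/m}$. Let $u$ be the word of $h_{n/m}$, or one of its two words in the product case. It has length $O(n)$. The corresponding word of $h_i$ is the shortest prefix of $u$ with ratio at most $x2^{-mi}$, where $x>0$ depends on $w$ but not on $i$. As $x$ varies, this sequence of prefixes changes at only $O(n^2)$ values. So given $h_{n/m}$, there are $n^{O(1)}$ possible atoms of $\cA_n$, as claimed.

The variables $(\mathcal G,[U]_n)$ and $([\Lambda]_{2n},\Theta_2)$ determine each other. Averaging \eqref{eq:Delta} therefore gives
\begin{align*}
\EE\Delta(\mathcal G)&=I(\cA_n;[\Lambda]_{2n},\Theta_2\,|\,[\Lambda]_n)\\
&\le I([Z]_n;[\Lambda]_{2n}\,|\,[\Lambda]_n)+I([Z]_n;\Theta_2\,|\,[\Lambda]_{2n})+O(\log n).
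\end{align*}
By the chain rule and the way $\Theta_2$ was chosen,
\begin{align*}
I([Z]_n;\Theta_2\,|\,[\Lambda]_{2n})&\le I([Z]_{2n},[\Lambda]_{2n};\Theta_2\,|\,[\Theta]_n)\\
&=I([Z]_{2n};\Theta_2\,|\,[\Theta]_n)=I([Z]_{2n};[\Theta]_{2n}\,|\,[\Theta]_n).\qedhere
\end{align*}
\end{proof}

The next lemma is where the assumption $\gamma>\sigma-1$ enters. It says that there is room for only few parallel lines carrying large Cantor sets. Write $H_g$ for entropy under $\PP_g$.

\begin{lem}\label{lem:room}
For every $g$ we have $H_g([U]_n)\le(1-\kappa)n+\Delta(g)+O(1)$.
\end{lem}

\begin{proof}
Fix $g$ and an atom of $\cA_n$. This fixes $\Theta_1$ and $h=h_{n/m}$. By (K1), the set $h(K)$ meets $O(2^{\sigma n})$ cells of $\cD_{2n}$. For every possible outcome, the set $\zeta_w([\omega_1\dots\omega_{n/m}])$ lies in $\Lambda\cap h(K)$. It contains $b^{n/m}=2^{\gamma n}$ points separated by a constant times $2^{-2n}$. So $\Lambda$ meets at least a constant times $2^{\gamma n}$ of these cells.

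Since $\Theta_1$ is fixed, any one cell met by $\Lambda$ nearly determines $[P]_{2n}$. Counting incidences between cells and values of $[P]_{2n}$, we find that $[U]_n$ has $O(2^{(\sigma-\gamma)n})$ possible values. Hence $H_g([U]_n\,|\,\cA_n)\le(1-\kappa)n+O(1)$. The mutual information of $[U]_n$ and $\cA_n$ under $\PP_g$ is at most $\Delta(g)$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:finite}}

Let $\delta$ be given by Proposition \ref{prop:growth} for $\gamma$, $\varepsilon$ and the constant $C$ of Lemma \ref{lem:branching}. None of these depends on $\eta$, $Q$ or $n_*$. We may assume that $\delta\le\kappa/16$. Choose $\eta=c\delta/18$.

An atom of $\cA_n$ determines $t\xi$ up to $O(2^{-n})$. So for every $g$,
\[
H_g([U+t\xi]_n)\ge H_g([U]_n\,|\,\cA_n)-C_1\ge H_g([U]_n)-\Delta(g)-C_1,
\]
with $C_1=O(1)$. Thus the quantity
\[
\Xi(g)=H_g([U+t\xi]_n)-H_g([U]_n)+2\Delta(g)+C_1
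\]
satisfies $\Xi(g)\ge\Delta(g)\ge0$. By Lemmas \ref{lem:scale}, \ref{lem:symmetry} and \ref{lem:independence},
\[
\EE\,\Xi(\mathcal G)\le2\eta n+O(\log n)\le3\eta n.
\]
By Lemma \ref{lem:apart}, there is a value $g$ for which $|t|\ge2^{-\varepsilon n}$ and $\Xi(g)\le18\eta n/c=\delta n$. For this $g$ all hypotheses of Proposition \ref{prop:growth} hold. Together with Lemma \ref{lem:room}, it gives
\[
(1-\tfrac78\kappa)n\le H_g([U]_n)\le(1-\kappa)n+\tfrac1{16}\kappa n+O(1).
\]
This is false for large $n$. \qed

\section{Resonance}\label{sec:conclusion}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:planar}}

In the product case, identify $F$ with $\{(g^{-1}y,y)\mid y\in F\}$. This is a bi-Lipschitz copy of $F$ in $X\times Y$, and it lies on a $C^1$ arc with admissible tangents. So in both cases we have $F\subseteq K\cap\Gamma$. Suppose that $\dim_LF>\max\{0,\sigma-1\}$. Lemma \ref{lem:straighten} provides an adapted Cantor set to which Proposition \ref{prop:finite} applies.

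Along every branch, some value of $s(\ell_w)$ now occurs infinitely often. There are only countably many nodes. So there is a node $w$ such that, with positive probability, a uniformly random branch through $w$ returns to the value $s(\ell_w)$ infinitely often. By the Borel--Cantelli lemma, for infinitely many $k$ at least $b^k/k^2$ of the words $w'$ of length $k$ satisfy $s(\ell_{ww'})=s(\ell_w)$.

For such a word, $h_{w'}=f_w^{-1}f_{ww'}$ is a cylinder map of level $mk$, and $\chi(h_{w'})=0$ by \eqref{eq:cocycle}. By (K3), there is a set $W_k$ of these words for which the maps $h_{w'}$ have a common linear part, with $|W_k|\to\infty$ along our sequence of $k$.

For large $k$ each $h_{w'}$ is a contraction. Its fixed point lies in $h_{w'}(K)$, and hence within $O(2^{-mk})$ of the set $\zeta_w([w'])\subseteq\ell_w$. These sets are separated from each other by a constant times $2^{-mk}$. So the fixed points for $w'\in W_k$ all lie within $O(2^{-mk})$ of $\ell_w$, and two of them are at distance at least a constant times $|W_k|2^{-mk}$. For large $k$ these two points are distinct, and the line through them is close enough in direction to $\ell_w$ to be admissible.

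In the conformal case, $\chi=0$ means that the two maps are homotheties. Their fixed points differ, contrary to the hypothesis of Theorem \ref{thm:planar}. In the product case, write the two maps as $\varphi_u\times\psi_v$ and $\varphi_{u'}\times\psi_{v'}$. They have the same linear part and $\chi=0$, so $\alpha_u=\alpha_{u'}=\beta_v=\beta_{v'}$. Their fixed points differ in both coordinates, so $u\ne u'$ and $v\ne v'$. Thus $\Phi,\Psi$ are resonant, contrary to the hypothesis of Theorem \ref{thm:main}. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:classification}]
Theorem \ref{thm:main} shows that (1) implies (2), and clearly (3) implies (1). Assume (2), with words $u\ne u'$ and $v\ne v'$. Choose an even $k$ such that $\lambda=\alpha_u^k<1/2$. The maps $\varphi_u^k$ and $\varphi_{u'}^k$ both have derivative $\lambda$, and they are distinct by the open set condition. Their attractor is an affine copy of the central Cantor set of ratio $\lambda$, and it lies in $X$. The same applies to $\psi_v^k$, $\psi_{v'}^k$ and $Y$.
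\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:embedding}]
Fix $i$. Since $X$ is not a point, some $\varphi_{i'}$ has a different fixed point from $\varphi_i$. Then $\varphi_i^k\varphi_{i'}$ and $\varphi_{i'}\varphi_i^k$ are distinct maps with the same derivative. For large $k$ they form a strongly separated system, whose attractor $X'\subseteq X$ has positive dimension. The set $F=g(X')\subseteq Y$ satisfies
\[
\dim_LF=\dim X'>\max\{0,\dim X'+\dim Y-1\}.
\]
By Theorem \ref{thm:main}, some positive power of $\alpha_i^k\alpha_{i'}$ equals some $\beta_v$. So for all large $k$, the number $\log\alpha_i+\frac1k\log\alpha_{i'}$ belongs to the rational cone generated by the $\log\beta_j$. Inside the finite-dimensional $\mathbb Q$-vector space spanned by the logarithms of all the ratios, this cone is defined by finitely many non-strict rational linear inequalities. Letting $k\to\infty$ in each of them shows that the cone contains $\log\alpha_i$.
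\end{proof}

\end{document}
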